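\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\paa}{\partial}
\newcommand{\mex}{\widetilde\alpha}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
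\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{An upper bound for the variance of the spectral numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hertling's formula for the variance of the spectrum of a quasihomogeneous
singularity is extended to an inequality for all isolated hypersurface
singularities. It follows that the variance is always less than one twelfth
of the number of variables, and that Hertling's recently disproved conjecture
is true up to a factor 2.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:(\C^{n+1},0)\to(\C,0)$ have an isolated singularity with Milnor
number $\mu$. Its spectral numbers \cite{St}\cite{AGV} are rational numbers
$-1<\alpha_1\leq\dots\leq\alpha_\mu<n$ which lie symmetrically around
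$\frac{n-1}{2}$. We study their {\it variance}
\[
\Var(f):=\frac1\mu\sum_{i=1}^\mu\Bigl(\alpha_i-\frac{n-1}{2}\Bigr)^2 .
\]
If $f$ is quasihomogeneous of degree 1 with weights $w_0,\dots,w_n$, then
$\alpha_1=|w|-1$, where $|w|:=\sum w_i$, and Hertling \cite{He1} proved
\begin{equation}\label{hertling}
\Var(f)=\frac{\alpha_\mu-\alpha_1}{12}\ .
\end{equation}
An elementary proof is due to Dimca \cite{Di}.

Hertling conjectured that \eqref{hertling} holds for every $f$ with $\leq$ in
place of $=$. This was proved by M. Saito \cite{SM3} for irreducible plane
curves and by Br\'elivet \cite{Br} for all plane curves. But it fails for
$n\geq3$: counterexamples have just been found by Becerra, Katzarkov and
Lupercio \cite{BKL1} and by Ma (cf.\ \cite{BKL2}, which also proves the
inequality for a class of surfaces).

Even the weaker inequality $\Var(f)<\frac{n+1}{12}$ has, to our knowledge,
remained open. It is the variance case of the weak conjecture of Br\'elivet
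and Hertling on Bernoulli moments \cite{BH}. With $\leq$ it is also predicted
by the conjecture of Eriksson and Freixas i Montplet \cite{EF} that the
Irwin--Hall distribution dominates the spectrum in convex order.

Our main result is an inequality which holds for all $f$ and which reduces to
\eqref{hertling} for quasihomogeneous $f$. Call weights
$w_0,\dots,w_n\in(0,1)\cap\Q$ {\it admissible} for $f$ if, for some constant
$C$ and all $x$ near 0,
\begin{equation}\label{adm}
\max_i|x_i|^{1/w_i}\leq C\cdot\max_i
\Bigl|\frac{\paa f}{\paa x_i}(x)\Bigr|^{1/(1-w_i)} .
\end{equation}
The weights of a semiquasihomogeneous singularity of degree 1 are admissible,
by homogeneity of its principal part. Every $f$ has admissible weights: there
are a rational number $\theta\geq1$ and $c>0$ with $|df(x)|\geq c|x|^\theta$
near 0 ({\L}ojasiewicz inequality), and one can take $w_i=\frac1{\theta+1}$.

\begin{theorem}\label{main}
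Let $f$ be any isolated hypersurface singularity and let $w_0,\dots,w_n$ be
admissible weights. Then
\begin{align}
\Var(f)&\leq\frac{\alpha_\mu-(|w|-1)}{12}\ ,\label{mainA}\\
\Var(f)&\leq\frac{n+1-2|w|}{12}\ .\label{mainB}
\end{align}
Equality holds in \eqref{mainB} if and only if $f$ is semiquasihomogeneous of
degree 1 with these weights. In that case \eqref{mainA} is an equality as
well, and both are the formula \eqref{hertling}.
\end{theorem}

\begin{corollary}\label{cor}
a) Every isolated hypersurface singularity satisfies
\[
\Var(f)<\frac{\alpha_\mu+1}{12}<\frac{n+1}{12}
\qquad\text{and}\qquad
\Var(f)\leq\frac{n+1}{12}\cdot\frac{\theta-1}{\theta+1}\ .
\]
b) If $f$ has multiplicity $d\geq3$, then
$\Var(f)<\frac{d-1}{d-2}\cdot\frac{\alpha_\mu-\alpha_1}{12}$.

\noindent
c) Every isolated hypersurface singularity with $\mu>1$ satisfies
\[
\Var(f)<\frac{\alpha_\mu-\alpha_1}{6}\ .
\]
\end{corollary}

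There are three ingredients in the proof.

1) The Frobenius manifold of $f$ and Hertling's theorem that its G-function
is holomorphic (chapter 2). In \cite{He1} this is applied at a zero of the
Euler field. The origin is such a zero only if $f$ is quasihomogeneous. Here
it is applied along arcs.

2) A lower bound for the order of an isomonodromic $\tau$-function along an
arc on which poles collide (chapter 3). Together with 1) it bounds the
Hessians of a deformation of $f$ by a power of its critical values. The
exponent is given by the variance (chapter 4).

3) An estimate in terms of $\alpha_1$ for the volume of the set where $df$
is small (chapter 5).

Theorem \ref{main} and Corollary \ref{cor} are deduced in chapter 6. We do not
determine the best constant in Corollary \ref{cor} c), and we do not decide
Hertling's conjecture for $n=2$.

\section{Frobenius manifold and G-function}

References to \cite{He1} use the numbering of the arXiv version. A full
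account of the material is in \cite{He2}.

Let $(F_t)_{t\in M}$ be a representative of a semiuniversal unfolding of $f$
over a small ball $M\subset\C^\mu$. Let $x^{(1)},\dots,x^{(\mu)}$ be the
critical points of $F_t$, repeated according to their Milnor numbers, and put
\[
u_j:=F_t(x^{(j)})\ ,\qquad h(t):=\prod_{j=1}^\mu\Hess F_t(x^{(j)})\ ,
\]
where $\Hess$ is the Hessian determinant. The function $h$ and the elementary
symmetric functions of the $u_j$ are holomorphic on $M$. The set $\BB\subset M$
where two of the $u_j$ coincide is a proper analytic subset.

\begin{theorem}\label{frob}
(K. Saito \cite{SK}, M. Saito \cite{SM1}; see \cite{He1} Theorems 4.1 and 4.2)
$M$ carries a structure $(\circ,e,E,g)$ of a Frobenius manifold such that
$T_tM$ is the sum of the Jacobi algebras of $F_t$ and $E|_t$ is the class of
$F_t$. The traceless part $\VV$ of $\nabla E$ is flat, skewsymmetric and
semisimple, with eigenvalues $\frac{n-1}{2}-\alpha_i$.
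\end{theorem}

We trivialize $TM$ by flat vector fields. Then $\VV$ is a constant matrix, and
\begin{equation}\label{trV}
\tr\VV^2=\mu\Var(f)\ .
\end{equation}
Locally on $M-\BB$ the $u_j$ are canonical coordinates, with idempotent fields
$e_j=\paa/\paa u_j$ and $E=\sum u_je_j$. Let $P_j$ be the projection
$e_j\circ$ and set
\[
A_j:=P_j\VV\ ,\qquad \omega:=\sum_{i<j}\tr(A_iA_j)\,d\log(u_i-u_j)\ .
\]
The 1-form $\omega$ is defined on all of $M-\BB$. We use the holomorphy of the
G-function in the following form.

\begin{theorem}\label{G}
(\cite{He1} Theorem 6.3) The form $\omega-\frac1{24}\,d\log h$ extends
holomorphically to $M$.
\end{theorem}

{\bf Proof:}
Only a translation is needed. Let $V_{ij}$, $\tau_I$ and $H_{op}$ be as in
\cite{He1}, so that $\det H_{op}=\prod g(e_j,e_j)^{-1}$. By Theorem 6.1 e) and
(6.9) there, $\tr(A_iA_j)=-V_{ij}^2$ and $\omega=-2\,d\log\tau_I$. By (6.1),
(6.4) and Theorems 4.1 and 6.3 there, the form
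\[
dG=d\log\tau_I+\tfrac1{48}\,d\log\det H_{op}
\]
is holomorphic on $M$. The Grothendieck residue pairing is a second
multiplication invariant metric on $M$, with value $1/\Hess F_t(x^{(j)})$ on
$(e_j,e_j)$. So $\det H_{op}$ and $h$ differ by a unit (\cite{He1} Lemma 5.2).
\hfill$\qed$

\bigskip
The connection in the next lemma is one of the second structure connections
(cf.\ \cite{Du}\cite{He2}). We repeat the short computation in order to fix the
signs.

\begin{lemma}\label{flat}
One has $A_j^2=0$ and $\sum A_j=\VV$. With an additional variable $\lambda$,
the connection $d-\sum_jA_j\,d\log(\lambda-u_j)$ is flat.
\end{lemma}

{\bf Proof:}
The $e_j$ are orthogonal and $\VV$ is skewsymmetric, so $P_j\VV P_j=0$. Also
$\sum P_j=1$. Put $\CC=\sum P_j\,du_j$ and $U=\sum u_jP_j$, so that
$\CC(X)=X\circ$ and $U=E\circ$. Potentiality and the Euler field condition give
$d\CC=0$ and $dU=\CC+[\VV,\CC]$. The form $\vartheta=d\lambda-\CC$ is closed,
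commutes with $S=(\lambda-U)^{-1}$, and satisfies
$\vartheta\wedge\vartheta=0$. Hence
\[
d(S\vartheta)=-S(\vartheta+\VV\vartheta-\vartheta\VV)S\wedge\vartheta
=S\vartheta\VV\wedge S\vartheta\ .
\]
Therefore $d-S\vartheta\VV$ is flat, and this is the connection in question.
\hfill$\qed$

\section{Schlesinger families}

In this chapter $\Delta\subset\C$ is a disc around 0 with coordinate $\eps$,
and $\Delta^*=\Delta-\{0\}$.

\begin{definition}
A {\it Schlesinger family} of rank $p$ consists of holomorphic functions
$u_1,\dots,u_m$ on $\Delta$, with pairwise different values at each point of
$\Delta^*$, and holomorphic maps $A_1,\dots,A_m:\Delta^*\to\End(\C^p)$ with
{\it nilpotent} values, such that the connection
\[
\nabla=d-\sum_{j=1}^mA_j\,d\log(\lambda-u_j)
\]
in the variables $(\lambda,\eps)$ is flat. Its {\it order} is
\[
R:=\Res_{\eps=0}\ \sum_{i<j}\tr(A_iA_j)\,d\log(u_i-u_j)\ .
\]
\end{definition}

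So $R$ is the order at $\eps=0$ of the $\tau$-function of the family. Nothing
is assumed about the growth of the $A_j$. With $y=1/\lambda$ and
$L:=\sum A_j$ one has
\begin{equation}\label{infty}
\nabla=d+L\,\frac{dy}{y}-\sum_jA_j\,d\log(1-yu_j)\ ,
\end{equation}
and flatness shows that $L$ is constant.

\begin{theorem}\label{order}
a) Every Schlesinger family satisfies $\re R\geq0$.

b) If $L$ is semisimple with rational eigenvalues and if all $u_j$ are
divisible by $\eps^r$, then $\re R\geq\frac r2\tr L^2$.
\end{theorem}

If the $u_j(0)$ are pairwise different, a) is contained in the theorem of Miwa
and Malgrange that the $\tau$-function is holomorphic \cite{Mi}\cite{Mal}. We
need arbitrary collisions. The proof computes Chern classes from residues, in
the manner of \cite{Oh} and \cite{EV} (Appendix B), and then passes to tensor
powers, as in the proof of Bogomolov's inequality \cite{Bo}.

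\begin{lemma}\label{linear}
There is a constant $C$, depending only on $u_1,\dots,u_m$, such that
$\re R\geq-Cp$ for all Schlesinger families with these $u_j$ and of any
rank $p$.
\end{lemma}

{\bf Proof:}
{\it Step 1: a surface.}
After shrinking $\Delta$ the $u_j$ are bounded. Starting from
$\P^1_\lambda\times\P^1_\eps$, blow up common points of the graphs
$\lambda=u_j(\eps)$ until their strict transforms $D_1,\dots,D_m$ are
disjoint. This gives a smooth projective surface $X$ with a map
$\pi:X\to\P^1_\eps$. Each center lies on a section, so it is a smooth point of
the fiber. Therefore $\pi^{-1}(0)=\sum X_a$ is reduced. With
$D_\infty=\{\lambda=\infty\}$, the divisor
\[
D=\sum_aX_a+\sum_{j=1}^mD_j+D_\infty
\]
has simple normal crossings in $\pi^{-1}(\Delta)$. Let $q_j$ and $q_\infty$ be
the points of $D_j$ and $D_\infty$ over $\eps=0$.

\smallskip
{\it Step 2: a bundle.}
We extend the trivial bundle of rank $p$ from $X-\pi^{-1}(0)$ to a vector
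bundle $\EE$ on $X$ on which $\nabla$ has, over $\Delta$, logarithmic poles
along $D$.

On $\pi^{-1}(\Delta)-D_\infty$ take the unique logarithmic extension whose
residues have eigenvalues with real parts in $[0,1)$ (\cite{De} II 5.4). Over
$\Delta^*$ it is the given trivial bundle, because the $A_j$ are nilpotent.

Near $q_\infty$ write $\nabla=d+\Omega_1dy+\Omega_2d\eps$. By \eqref{infty},
$\Omega_2$ is holomorphic for small $y$ and $\eps\in\Delta^*$, and it vanishes
for $y=0$. Fix $\eps_0\in\Delta^*$ and let $\Psi$ be the multivalued solution
of $\paa_\eps\Psi=-\Omega_2\Psi$ with $\Psi(y,\eps_0)=1$. Then
$\Psi(0,\eps)=1$. By flatness, the connection is $d+\Omega_1(y,\eps_0)dy$ in
the frame $\Psi$. A loop around $\eps=0$ changes $\Psi$ into $\Psi\,T(y)$,
where $T$ is a horizontal endomorphism for this connection and $T(0)=1$. The
characteristic polynomial of $T$ is thus constant, and
$T=\exp(2\pi iN)$ with $N(y)$ holomorphic, nilpotent, horizontal and $N(0)=0$.
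The frame $\Phi=\Psi\exp(-N\log\eps)$ is single valued, and in this frame
\[
\nabla=d+\Omega_1(y,\eps_0)\,dy-N(y)\frac{d\eps}{\eps}\ .
\]
By uniqueness, $\Phi$ is a frame of the extension above where $y\neq0$. We use
it to define $\EE$ near $q_\infty$. As $\Phi(0,\eps)=1$, the standard frame
trivializes $\EE|_{D_\infty}$.

Denote by $\Gamma_Y$ the residue of $\nabla$ along a component $Y$ of $D$, and
write $\Gamma_a$ if $Y=X_a$. At a crossing point the two residues commute. The
residue along $D_j$ is nilpotent, and the residue along the fiber vanishes at
$q_\infty$. Hence
\begin{equation}\label{cross}
\tr(\Gamma_Y\Gamma_{Y'})=0\quad\text{at the crossing points }
q_1,\dots,q_m,q_\infty\ .
\end{equation}
Since $\tr A_j=0$, the standard section of $\det\EE$ is horizontal. Its order
along $X_a$ is therefore $-\tr\Gamma_a$. So
\begin{equation}\label{c1}
c_1(\EE)=-\sum_a\tr(\Gamma_a)\,[X_a]\ ,\qquad
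\tr\Gamma_a\in\{0,\dots,p-1\}\ .
\end{equation}

\smallskip
{\it Step 3: the second Chern character.}
We claim that
\begin{equation}\label{ch2}
\ch_2(\EE)=-R-\frac12\sum_{X_a\cap X_b}\tr\bigl((\Gamma_a-\Gamma_b)^2\bigr)\ ,
\end{equation}
where the sum runs over the nodes of $\pi^{-1}(0)$.

Choose a hermitian metric on $\EE$ which is the standard one on $D_\infty$ and
outside of $\pi^{-1}(\Delta')$, for a smaller closed disc
$\Delta'\subset\Delta$. Let $\nabla'$ be its Chern connection, let $\Theta$ be
$\frac{i}{2\pi}$ times its curvature, and let $\eta=\nabla-\nabla'$. From
$\overline\paa(dz/z)=2\pi i\,[z=0]$ one gets the equation of
$\End(\EE)$-valued currents
\begin{equation}\label{PL}
\Theta+\sum_Y\Gamma_Y\,[Y]=\frac1{2\pi i}\,\overline\paa\eta
\end{equation}
on $\pi^{-1}(\Delta)$. The form $\Theta$ is $\overline\paa$-closed and has
compact support there. Multiplying with it and integrating the trace gives
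\begin{equation}\label{sumY}
2\ch_2(\EE)=\int_X\tr(\Theta\wedge\Theta)=-\sum_Y\int_Y\tr(\Gamma_Y\Theta)\ .
\end{equation}
The curve $D_\infty$ contributes nothing, as $\Theta|_{D_\infty}=0$.

For $Y=D_j$ put $z=\lambda-u_j$, and for $Y=X_a$ put $z=\eps$. Restricting
$\nabla$ to $Y$ and subtracting $\Gamma_Y\,dz/z$ yields a logarithmic
connection $\nabla^Y$ on $\EE|_Y$. Its residue at a crossing point $Y\cap Y'$
is $\Gamma_{Y'}-\ord_{Y'}(z)\Gamma_Y$. Formula \eqref{PL} holds on the curve
$Y$ for $\nabla^Y$ as well. We multiply it with the holomorphic endomorphism
$\Gamma_Y$, take the trace and use Stokes' theorem.

For $Y=D_j$ the point $q_j$ contributes nothing, by \eqref{cross} and
$\tr\Gamma_Y^2=0$. Outside of $\Delta'$ one has $\nabla'=d$,
$\Gamma_Y=-A_j$ and $\nabla^Y=d-\sum_{l\neq j}A_l\,d\log(u_j-u_l)$. So the
boundary term gives
\[
\int_{D_j}\tr(\Gamma_Y\Theta)
=\Res_{\eps=0}\sum_{l\neq j}\tr(A_jA_l)\,d\log(u_j-u_l)\ .
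\]
These numbers add up to $2R$. For $Y=X_a$ there is no boundary, and by
\eqref{cross} only the nodes on $X_a$ contribute:
\[
\int_{X_a}\tr(\Gamma_a\Theta)
=\sum_{b\neq a,\ X_b\cap X_a\neq\emptyset}
\tr\bigl(\Gamma_a(\Gamma_a-\Gamma_b)\bigr)\ .
\]
Inserting this into \eqref{sumY} proves \eqref{ch2}.

\smallskip
{\it Step 4: Riemann--Roch.}
Let $\LL=\OO_X(-D_\infty)$. Then $\chi(\LL)=0$. On the fibers over $\eps\neq0$
the bundle $\EE\otimes\LL$ is $\OO(-1)^p$ and has no cohomology. So the torsion
free sheaf $\pi_*(\EE\otimes\LL)$ is zero, and $R^1\pi_*(\EE\otimes\LL)$ is
supported at 0. Therefore
\[
0\geq\chi(\EE\otimes\LL)
=\ch_2(\EE)-c_1(\EE)\cdot\bigl(D_\infty+\tfrac12K_X\bigr)\ .
\]
With \eqref{c1} this gives $\ch_2(\EE)\leq C_1p$, where $C_1$ depends only on
$X$. At a node, each eigenvalue $\delta$ of $\Gamma_a-\Gamma_b$ satisfies
$|\re\delta|<1$ and hence $\re(\delta^2)<1$. If $\nu$ is the number of nodes,
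\eqref{ch2} yields $\re R\geq-(C_1+\frac\nu2)\,p$.
\hfill$\qed$

\bigskip
{\bf Proof of Theorem \ref{order}:}
a) The $k$-th tensor power of $\nabla$ is a Schlesinger family of rank $p^k$
with the same $u_j$ and with the nilpotent matrices
$A_j^{(k)}=\sum1\otimes\dots\otimes A_j\otimes\dots\otimes1$. Because of
$\tr A_j=0$,
\[
\tr\bigl(A_i^{(k)}A_j^{(k)}\bigr)=kp^{k-1}\tr(A_iA_j)\ .
\]
Lemma \ref{linear} gives $kp^{k-1}\re R\geq-Cp^k$. Now let $k\to\infty$.

b) A base change $\eps\mapsto\eps^k$ multiplies $R$ and $r$ by $k$. So we may
suppose that $rL$ has integer eigenvalues. Substitute
$\lambda=\eps^r\widetilde\lambda$ and $u_j=\eps^r\widetilde u_j$ and use the
frame $\eps^{rL}$. Then $\nabla$ becomes
$d-\sum\widetilde A_j\,d\log(\widetilde\lambda-\widetilde u_j)$ with
$\widetilde A_j=\eps^{-rL}A_j\eps^{rL}$. This is a Schlesinger family of order
\[
R-r\sum_{i<j}\tr(A_iA_j)=R-\frac r2\tr L^2\ ,
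\]
and a) applies to it.
\hfill$\qed$

\section{Hessians and critical values}

We return to the notations of chapter 2.

\begin{theorem}\label{hess}
For any isolated hypersurface singularity $f$ there is a constant $C$ such
that for all $t\in M$ near 0
\[
\prod_{j=1}^\mu\bigl|\Hess F_t(x^{(j)})\bigr|
\leq C\cdot\Bigl(\max_j|u_j|\Bigr)^{12\mu\Var(f)} .
\]
The same holds for every unfolding of $f$.
\end{theorem}

{\bf Proof:}
The case $\mu=1$ is trivial, so let $\mu\geq2$. Consider an arc
$\varphi:\Delta\to M$ with $\varphi(\Delta^*)\cap\BB=\emptyset$. After a finite
base change the $u_j$ are holomorphic functions on $\Delta$. The $P_j$ are the
eigenprojections of $E\circ$, so the $A_j$ are single valued on $\Delta^*$. By
Lemma \ref{flat} we have a Schlesinger family with $L=\VV$. By Theorem \ref{G}
its order is $\frac1{24}\ord(h\circ\varphi)$. Theorem \ref{order} b) and
\eqref{trV} give
\begin{equation}\label{arc}
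\ord(h\circ\varphi)\geq12\mu\Var(f)\cdot\min_j\ord u_j\ .
\end{equation}

Let $\sigma_k$ be the elementary symmetric functions of the $u_j$, and let $I$
be the ideal generated by the $\sigma_k^{\mu!/k}$. The functions
$\max|u_j|^{\mu!}$ and $\max|\sigma_k|^{\mu!/k}$ bound each other up to
constant factors. Take a log resolution of $I\cdot(h)$. Applying \eqref{arc} to
general transversal arcs, one finds
$\mu!\,\ord_Yh\geq12\mu\Var(f)\ord_YI$ for each component $Y$ of the normal
crossing divisor. So $|h|/(\max|u_j|)^{12\mu\Var(f)}$ is locally bounded on the
resolution. By properness it is bounded near $0\in M$.

Any unfolding is induced from $F$ by a base change and a family of coordinate
changes. The latter preserve the critical values and multiply the Hessians by
units.
\hfill$\qed$

\bigskip
We will apply this to linear perturbations of $f$. From now on $w$ is a system
of admissible weights. For $x,\xi\in\C^{n+1}$ put
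\[
\|x\|:=\max_i|x_i|^{1/w_i}\ ,\qquad\|\xi\|_*:=\max_i|\xi_i|^{1/(1-w_i)}\ .
\]
Regard $df=(\paa_0f,\dots,\paa_nf)$ as a map to $\C^{n+1}$. Then \eqref{adm}
reads $\|x\|\leq C\|df(x)\|_*$.

\begin{lemma}\label{small}
Near 0, the functions $x_i\paa_if$ and $f$ are $O(\|df\|_*)$.
\end{lemma}

{\bf Proof:}
One has $|x_i\paa_if|\leq\|x\|^{w_i}\|df\|_*^{1-w_i}=O(\|df\|_*)$. By the chain
rule, $\ord f\geq\min_i\ord(x_i\paa_if)$ along every arc through 0. So $f$ is
integral over the ideal $(x_0\paa_0f,\dots,x_n\paa_nf)$, as is well known, and
$|f|=O(\max_i|x_i\paa_if|)$ \cite{LT}.
\hfill$\qed$

\bigskip
Fix a bounded neighborhood $W$ of 0 on which \eqref{adm} and Lemma \ref{small}
hold, on which $df$ vanishes only at 0, and which $df$ maps properly, with
degree $\mu$, onto a neighborhood of 0. Define
\[
W(\rho):=\{x\in W\ |\ \|df(x)\|_*\leq\rho\}\ .
\]
Volumes and integrals over complex vector spaces refer to the Lebesgue measure.

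\begin{corollary}\label{lower}
There is $c>0$ such that for all small $\rho>0$
\[
\vol W(\rho)\geq c\,\rho^{2(n+1-|w|-12\Var(f))}\ .
\]
\end{corollary}

{\bf Proof:}
Let $\|\xi\|_*\leq\rho$. The critical points of $f-\sum\xi_ix_i$ are the
solutions of $df(x)=\xi$. The critical values are $O(\rho)$ by Lemma
\ref{small}. By Theorem \ref{hess}, at least one solution satisfies
$|\Hess f(x)|\leq C'\rho^{12\Var(f)}$, with $C'$ independent of $\xi$ and
$\rho$. Now
\[
\vol W(\rho)=\int_{\|\xi\|_*\leq\rho}\ \sum_{df(x)=\xi}|\Hess f(x)|^{-2}\,d\xi\ ,
\]
and the domain of integration has volume $\pi^{n+1}\rho^{2(n+1-|w|)}$.
\hfill$\qed$

\section{Minimal exponent}

The aim of this chapter is an upper bound for $\vol W(\rho)$.

Let $Q\neq0$ be a polynomial with $Q(0)=0$ and with local Bernstein--Sato
polynomial $b_Q(\sigma)$ at 0. The roots of $b_Q$ are negative rational
numbers. The {\it minimal exponent} $\mex(Q)$ is the negative of the largest
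root of $b_Q(\sigma)/(\sigma+1)$ (and $\infty$ if there is none). We need four
known facts.

\begin{list}{}{}
\item[1)] $\mex(f)=\alpha_1+1$ for an isolated singularity (Malgrange,
Varchenko; cf.\ \cite{SM2}\cite{MP}).
\item[2)] $\mex(Q_1+Q_2)=\mex(Q_1)+\mex(Q_2)$ if $Q_1$ and $Q_2$ depend on
disjoint sets of variables and $Q_2$ is quasihomogeneous (\cite{SM2}
Theorem 0.8).
\item[3)] $\mex(Q)\geq\mex(Q|_H)$ for a linear subspace $H$ with $Q|_H\neq0$
(\cite{MP} Theorem E).
\item[4)] $\mex(f)\leq\frac{n+1}{d}$ if $f$ has multiplicity $d\geq2$
(\cite{MP} Theorem E).
\end{list}

The minimal exponent controls the decay of oscillatory integrals. We need only
an averaged statement, which follows from the classical Mellin transform
argument.

\begin{lemma}\label{osc}
Let $0<b<\mex(Q)$ and let $N\geq b$ be an integer. For a smooth function
$\phi$ with compact support in a sufficiently small neighborhood of 0 put
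$I(\tau)=\int e^{2i\re(\tau Q)}\phi$, $\tau\in\C$. Then
\[
\int_\C I(T\eta)\,|\eta|^{2N}e^{-|\eta|^2}d\eta=O(T^{-2b})
\qquad\text{for }T\to+\infty\ .
\]
\end{lemma}

{\bf Proof:}
Let $Z(\sigma)=\int|Q|^{2\sigma}\phi$. Apply the functional equation
$b_Q(\sigma)Q^\sigma=P(\sigma)Q^{\sigma+1}$ $k$ times, in the holomorphic
variables only, and integrate by parts. This gives
\[
b_Q(\sigma)\cdots b_Q(\sigma+k-1)\,Z(\sigma)=\int|Q|^{2\sigma}Q^k\phi_k(\sigma)\ ,
\]
where $\phi_k$ is a polynomial in $\sigma$ whose coefficients are test
functions. The right hand side is holomorphic for $\re\sigma>-\frac k2$. So in
$\re\sigma>-\mex(Q)$ the function $Z$ has at most simple poles, all at negative
integers, and it grows at most polynomially at infinity in vertical strips.

For $a>0$ one has
$\int_\C e^{2i\re(\eta v)-a|\eta|^2}d\eta=\frac\pi ae^{-|v|^2/a}$. As a function
of $|v|^2$ this has the Mellin transform $\pi a^{z-1}\Gamma(z)$. Apply
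$(-\paa_a)^N$ at $a=1$ and put $v=TQ$. By Mellin inversion the integral in the
lemma equals
\[
\frac1{2i}\int_{\re z=z_0}(1-z)(2-z)\cdots(N-z)\,\Gamma(z)\,Z(-z)\,T^{-2z}dz
\]
for small $z_0>0$. The integrand is holomorphic for $0<\re z\leq b$ and decays
exponentially in this strip. Move the line of integration to $\re z=b$.
\hfill$\qed$

\begin{theorem}\label{upper}
Suppose that $f$ is a polynomial. For each $b<\alpha_1+1$ one has
$\vol W(\rho)=O(\rho^{2b})$ as $\rho\to0$.
\end{theorem}

Related comparisons of the minimal exponent with invariants of the Jacobian
ideal are studied in \cite{CKM} and \cite{Mu}. The idea here is to add to $f$
multiples of its partial derivatives and to integrate over their coefficients.
This confines the oscillatory integral to a region in which $f$ does not
oscillate.

\bigskip
{\bf Proof:}
Put $\beta=\alpha_1+1$ and let $0<b<\beta$. Choose, in this order,
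\begin{list}{}{}
\item[--] a rational number $\kappa>1$ with $\kappa(1-w_i)<1$ for all $i$,
\item[--] an integer $k\geq2$ such that the positive numbers
$a_i:=k-k\kappa(1-w_i)$ are integers,
\item[--] $\delta>0$ with $\kappa(1-w_i)-\delta(1+a_i)>1-w_i$ for all $i$,
\item[--] an integer $\ell\geq\beta/\delta$.
\end{list}
With new variables $s_1,\dots,s_\ell$, let $\psi=(\psi_\nu)$ be the tuple of
all the functions
\[
s_l^k\quad\text{and}\quad s_l^{a_i}\paa_if(x)
\qquad(1\leq l\leq\ell,\ 0\leq i\leq n)\ .
\]
With further variables $y_\nu$ put $Q=f(x)+\sum y_\nu\psi_\nu(x,s)$. On a linear
subspace $Q$ restricts to $f+\sum_ly_ls_l^k$, and $\mex(y_ls_l^k)=\frac1k$. So
1)--3) give
\[
\mex(Q)\geq B:=\beta+\frac\ell k\ .
\]

Take $\phi=\chi_1(x,s)\chi(y)$ with small support. Here $\chi_1\geq0$ is equal
to 1 near 0, and $\chi$ is the convolution square of a nonzero, nonnegative,
even test function. The Fourier transform
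$\widehat\chi(\zeta)=\int e^{2i\re(\sum y_\nu\zeta_\nu)}\chi(y)\,dy$ is then
rapidly decreasing, nonnegative, and positive at 0. Integration over $y$ gives
\begin{equation}\label{I}
I(\tau)=\int e^{2i\re(\tau f(x))}\,\widehat\chi(\tau\psi(x,s))\,
\chi_1(x,s)\,dx\,ds\ .
\end{equation}

Let $T=|\tau|$ be large. Call a point $(x,s)$ of the support of $\chi_1$
{\it negligible} if
\[
\max_l|s_l|\leq T^{-1/k-\delta}\qquad\text{or}\qquad
\max_\nu|\psi_\nu(x,s)|\geq T^{\delta-1}\ .
\]
The integral of $\widehat\chi(\tau\psi)\chi_1$ over the negligible points is
$O(T^{-2B})$. Indeed, the first condition defines a set of volume
$O(T^{-2\ell/k-2\ell\delta})$, and under the second one the rapid decay of
$\widehat\chi$ applies. At all other points
\[
|\paa_if(x)|\leq T^{\delta-1+a_i(1/k+\delta)}
=T^{-\kappa(1-w_i)+\delta(1+a_i)}\ .
\]
By the choice of $\delta$ and Lemma \ref{small}, $\tau f(x)$ tends to 0
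uniformly on these points. There the exponential in \eqref{I} has real part
$\geq\frac12$. Thus
\[
\re I(\tau)\geq\frac12\int\widehat\chi(\tau\psi)\,\chi_1\,dx\,ds-O(T^{-2B})\ .
\]

Fix $c_0\in(0,1)$ such that
$\widehat\chi(\zeta)\geq\frac12\widehat\chi(0)$ if all $|\zeta_\nu|\leq c_0$.
If $x\in W(T^{-\kappa})$ and $|s_l|\leq c_0T^{-1/k}$ for all $l$, then
$\chi_1=1$ and $|\tau\psi_\nu|\leq c_0$ for all $\nu$. With the decreasing
function $v(T):=T^{-2\ell/k}\vol W(T^{-\kappa})$ we obtain constants
$c_1,C_1>0$ with
\begin{equation}\label{reI}
\re I(\tau)\geq c_1v(|\tau|)-C_1|\tau|^{-2B}
\end{equation}
for large $|\tau|$. After enlarging $C_1$ this holds for all $\tau\neq0$,
because $I$ is bounded and $v(T)\leq T^{-2\ell/k}\vol W$.

Put $\tau=T\eta$ and integrate \eqref{reI} against
$|\eta|^{2N}e^{-|\eta|^2}d\eta$, where $N\geq B$. The last term contributes
$O(T^{-2B})$, and $v(T|\eta|)\geq v(T)$ for $|\eta|\leq1$. Lemma \ref{osc},
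applied with $b+\frac\ell k$, shows $v(T)=O(T^{-2b-2\ell/k})$. This means
$\vol W(\rho)=O(\rho^{2b/\kappa})$. The theorem follows, since $b/\kappa$ can
be taken arbitrarily close to $\beta$.
\hfill$\qed$

\section{Variance of the spectrum}

{\bf Proof of Theorem \ref{main}:}
Replacing $f$ by a Taylor polynomial of high degree changes neither the
spectrum, by finite determinacy, nor the validity of \eqref{adm}. So for
\eqref{mainA} we may suppose that $f$ is a polynomial. Comparing Corollary
\ref{lower} with Theorem \ref{upper} for $\rho\to0$ gives
\[
n+1-|w|-12\Var(f)\geq\alpha_1+1\ .
\]
Because of $\alpha_1+\alpha_\mu=n-1$, this is \eqref{mainA}.

By \eqref{adm}, $W(\rho)$ lies in the polydisc $\{\|x\|\leq C\rho\}$, which has
volume $O(\rho^{2|w|})$. So Corollary \ref{lower} also gives
$n+1-|w|-12\Var(f)\geq|w|$. This is \eqref{mainB}.

Suppose that \eqref{mainB} is an equality. Then
$\vol W(\rho)\geq c\rho^{2|w|}$. Write $\rho^wy=(\rho^{w_i}y_i)_i$. The sets
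\[
W'(\rho)=\{y\ |\ \|y\|\leq C,\ |\paa_if(\rho^wy)|\leq\rho^{1-w_i}
\text{ for all }i\}
\]
have volume $\geq c$ for small $\rho$. Assume that some $\paa_if$ has an
initial form $p$ of weighted degree $a<1-w_i$. Then
$\rho^{-a}\paa_if(\rho^wy)$ converges to $p(y)$ uniformly on
$\{\|y\|\leq C\}$. So $\sup_{W'(\rho)}|p|\to0$ and $\vol W'(\rho)\to0$, a
contradiction. Hence all monomials of $f$ have weighted degree $\geq1$. Let
$f_1$ be the part of degree 1. Putting $x=\rho^wy$ in \eqref{adm} and letting
$\rho\to0$ gives $\|y\|\leq C\|df_1(y)\|_*$. Thus $f_1$ has an isolated
singularity, and $f$ is semiquasihomogeneous.

Conversely, a semiquasihomogeneous singularity has the same spectrum as its
principal part \cite{AGV}. Then \eqref{hertling} holds, $\alpha_1=|w|-1$, and
$\alpha_\mu-\alpha_1=n+1-2|w|$. So \eqref{mainA} and \eqref{mainB} are
equalities.
\hfill$\qed$

\bigskip
{\bf Proof of Corollary \ref{cor}:}
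a) Apply Theorem \ref{main} with $w_i=\frac1{\theta+1}$ and use
$\alpha_\mu<n$.

b) By 1) and 4) in chapter 5, $\beta=\alpha_1+1\leq\frac{n+1}{d}$. Therefore
\[
\frac{\alpha_\mu+1}{\alpha_\mu-\alpha_1}=\frac{n+1-\beta}{n+1-2\beta}
\leq\frac{d-1}{d-2}\ ,
\]
and b) follows from a).

c) By the splitting lemma, $f$ is equivalent to the sum of a singularity of
multiplicity $\geq3$ and of squares of further variables. The squares only
shift the spectrum \cite{AGV}. Now use b) and $\frac{d-1}{d-2}\leq2$.
\hfill$\qed$

\begin{remarks}
a) The counterexample in \cite{BKL1} is $f=f_7+x_3^8$, where $f_7$ is a septic
form in $x_0,\dots,x_3$ whose critical locus is the $x_3$-axis. It has
$\alpha_1=-\frac37$, $\alpha_\mu=\frac{17}7$ and
$\Var(f)=\frac{40}{168}+\frac1{1009008}$, while
$\frac{\alpha_\mu-\alpha_1}{12}=\frac{40}{168}$. Outside of a cone around the
axis one has $|df|\geq c|x|^6$. Inside it, the relation
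$x_3^8=\sum x_i\paa_if-7f=O(|x|\,|df|)$ gives $|df|\geq c|x|^7$. So the weights
$w_i=\frac18$ are admissible, and \eqref{mainA} reads
$\Var(f)\leq\frac{41}{168}$.

\smallskip
b) By Corollary \ref{cor} c) and this example, the supremum of
$\Var(f)/(\alpha_\mu-\alpha_1)$ over all singularities with $\mu>1$, in all
dimensions, lies in the interval $(\frac1{12},\frac16]$.

\smallskip
c) Any upper bound for $\vol W(\rho)$ can be combined with Corollary
\ref{lower}. For example, $|df|^{-2b}$ is integrable near 0 if $b$ is less than
the log canonical threshold $\lct(J_f)$ of the Jacobian ideal. With equal
weights this gives
\[
\Var(f)\leq\frac{\theta}{\theta+1}\cdot\frac{n+1-\lct(J_f)}{12}\ .
\]

\smallskip
d) By \cite{EF} (Theorem 2), the contribution $\kappa_f^{\rm loc}$ of $f$ to
the asymptotics of the BCOV invariant of a Calabi--Yau degeneration satisfies
\[
(-1)^{n+1}\frac{\kappa_f^{\rm loc}}{\mu}
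=\frac{n-1}{24}-\frac{\Var(f)}2+\frac1{2\mu}\sum_{i=1}^\mu B_2(\{\alpha_i\})\ ,
\]
where $B_2(x)=x^2-x+\frac16\geq-\frac1{12}$. Positivity of this number
obstructs smooth fillings. In \cite{EF} it is derived for $\alpha_1>\frac12$
under the assumption that $f$ satisfies Hertling's inequality. By Corollary
\ref{cor} a) the number is always greater than $\frac{\alpha_1-2}{24}$. So it
is positive for all $f$ with $\alpha_1\geq2$, without that assumption.
\end{remarks}

\begin{thebibliography}{BKL2}
\bibitem[AGV]{AGV} Arnold, V.I., S.M. Gusein-Zade, A.N. Varchenko:\quad
Singularities of differentiable maps, volume II. Birkh\"auser, Boston 1988.
\bibitem[BKL1]{BKL1} Becerra, E., L. Katzarkov, E. Lupercio:\quad
A counterexample to Hertling's variance conjecture. arXiv:2612.09166.
\bibitem[BKL2]{BKL2} Becerra, E., L. Katzarkov, E. Lupercio:\quad
The geometry of spectral variance. arXiv:2612.15244.
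\bibitem[Bo]{Bo} Bogomolov, F.A.:\quad Holomorphic tensors and vector bundles
on projective varieties. Math. USSR Izv. {\bf 13} (1979), 499--555.
\bibitem[Br]{Br} Br\'elivet, T.:\quad The Hertling conjecture in dimension 2.
arXiv:math/0405489.
\bibitem[BH]{BH} Br\'elivet, T., C. Hertling:\quad Bernoulli moments of
spectral numbers and Hodge numbers. arXiv:math/0405501.
\bibitem[CKM]{CKM} Cluckers, R., J. Koll\'ar, M. Musta\c{t}\u{a}:\quad
The log canonical threshold and rational singularities. arXiv:2202.08425.
\bibitem[De]{De} Deligne, P.:\quad \'Equations diff\'erentielles \`a points
singuliers r\'eguliers. Lecture Notes in Math. 163, Springer 1970.
\bibitem[Di]{Di} Dimca, A.:\quad Monodromy and Hodge theory of regular
functions. In: New developments in singularity theory, Kluwer 2001, 257--278.
\bibitem[Du]{Du} Dubrovin, B.:\quad Geometry of 2D topological field theories.
In: Lecture Notes in Math. 1620, Springer 1996, 120--348.
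\bibitem[EF]{EF} Eriksson, D., G. Freixas i Montplet:\quad Spectrum of
singularities, analytic torsion and Calabi--Yau degenerations.
arXiv:2609.12849.
\bibitem[EV]{EV} Esnault, H., E. Viehweg:\quad Logarithmic de Rham complexes
and vanishing theorems. Invent. Math. {\bf 86} (1986), 161--194.
\bibitem[He1]{He1} Hertling, C.:\quad Variance of the spectral numbers.
arXiv:math/0007187. Published as: Frobenius manifolds and variance of the
spectral numbers. In: New developments in singularity theory, Kluwer 2001,
235--255.
\bibitem[He2]{He2} Hertling, C.:\quad Frobenius manifolds and moduli spaces for
singularities. Cambridge Tracts in Math. 151, Cambridge Univ. Press 2002.
\bibitem[LT]{LT} Lejeune-Jalabert, M., B. Teissier:\quad Cl\^oture int\'egrale
des id\'eaux et \'equisingularit\'e. Ann. Fac. Sci. Toulouse Math. {\bf 17}
(2008), 781--859.
\bibitem[Mal]{Mal} Malgrange, B.:\quad Sur les d\'eformations isomonodromiques,
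I, II. In: Math\'ematique et Physique, Progress in Math. 37, Birkh\"auser 1983,
401--438.
\bibitem[Mi]{Mi} Miwa, T.:\quad Painlev\'e property of monodromy preserving
deformation equations and the analyticity of $\tau$ functions.
Publ. RIMS {\bf 17} (1981), 703--721.
\bibitem[Mu]{Mu} Musta\c{t}\u{a}, M.:\quad On some invariants of hypersurface
singularities. arXiv:2603.15579.
\bibitem[MP]{MP} Musta\c{t}\u{a}, M., M. Popa:\quad Hodge ideals for
$\Q$-divisors, $V$-filtration, and minimal exponent.
Forum Math. Sigma {\bf 8} (2020), e19.
\bibitem[Oh]{Oh} Ohtsuki, M.:\quad A residue formula for Chern classes
associated with logarithmic connections. Tokyo J. Math. {\bf 5} (1982), 13--21.
\bibitem[SK]{SK} Saito, K.:\quad Period mapping associated to a primitive form.
Publ. RIMS {\bf 19} (1983), 1231--1264.
\bibitem[SM1]{SM1} Saito, M.:\quad On the structure of Brieskorn lattice.
Ann. Inst. Fourier {\bf 39} (1989), 27--72.
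\bibitem[SM2]{SM2} Saito, M.:\quad On microlocal $b$-function.
Bull. Soc. Math. France {\bf 122} (1994), 163--184.
\bibitem[SM3]{SM3} Saito, M.:\quad Exponents of an irreducible plane curve
singularity. arXiv:math/0009133.
\bibitem[St]{St} Steenbrink, J.H.M.:\quad Mixed Hodge structure on the
vanishing cohomology. In: Real and complex singularities, Oslo 1976,
Sijthoff and Noordhoff 1977, 525--562.
\end{thebibliography}

\end{document}
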